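# Orthogonal symmetries of Gromov–Witten invariants and the irrationality of special cubic fourfolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of Fay's obstruction to the rationality of special cubic fourfolds. The main observation is that blowing up a surface in a fourfold with $h^{2,0}=0$ multiplies the symmetry group of the genus-zero Gromov–Witten invariants by a full orthogonal group. This follows directly from the degeneration formula. We use neither Guéré's K3 theorem, Hodge atoms, nor Iritani's blow-up theorem. The Hasse invariant computation is replaced by an inspection of the lattice $\mathbb Z^3$.

## 1. Introduction

Varieties are smooth, connected, complex and projective. For a cubic fourfold $X$ with hyperplane class $h$, put $A(X)=H^4(X,\mathbb Z)\cap H^{2,2}(X)$. The Hassett divisor $\mathcal C_d$ parametrizes the cubics for which $A(X)$ has a primitive rank-two sublattice of discriminant $d$ containing $h^2$ [Ha].

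For a surface or fourfold $V$, let $T(V)$ be the orthogonal complement of the Hodge classes in the middle rational cohomology. Let $T(V)_{\mathbb Z}$ be its lattice of integral classes, modulo torsion. For a point or a curve, put $T(V)=0$.

A cubic $X\in\mathcal C_d$ is *Hodge-general* if $\operatorname{rk}A(X)=2$ and $\operatorname{End}_{\rm Hdg}T(X)=\mathbb Q$. Put $\beta_d=(d/2,-3)\in\operatorname{Br}(\mathbb Q)[2]$.

**Fay's theorem** [F, Theorem 1.1]. *Let $\mathcal C_d$ be nonempty.*

1. *If a Hodge-general $X\in\mathcal C_d$ is rational, then $\beta_d=0$. Equivalently, $d$ satisfies Huybrechts' condition $(**')$: every prime $p\equiv2\pmod 3$ has even exponent in $d/2$.*
2. *If $\beta_d\ne0$, a very general member of $\mathcal C_d$ is irrational. Every rational member then has either $\operatorname{rk}A(X)\ge3$, or $\operatorname{rk}A(X)=2$ and nontrivial real multiplication on $T(X)$.*

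We prove it in the following stronger form, which has no hypothesis on endomorphisms.

**Theorem 1.** *If $X\in\mathcal C_d$ is rational and $\operatorname{rk}A(X)=2$, then $d=2(x^2+xy+y^2)$ for coprime integers $x,y$.*

### Previous proofs

Fay starts from Guéré's theorem [G1] that the primitive cohomology of a rational cubic is, as a rational Hodge structure, a twist of $H^2$ of a K3 surface. That theorem contains the main difficulty. Its proof follows the atom method of Katzarkov–Kontsevich–Pantev–Yu [KKPY]. It uses Iritani's decomposition of the quantum $D$-module of a blow-up [I], non-archimedean spectral decompositions, and the quantum cohomology of the cubic. Fay then adds Hasse–Witt invariants, Zarhin's theorem, and a genericity argument for Hodge endomorphisms.

Two later works give integral information, and so offer other routes to Fay's theorem.

* OpenAI [O, Theorem 3.3] gives a blow-up formula for an algebra of Gromov–Witten operators on transcendental cohomology. I know this preprint only through [G2], according to which the proof uses the degeneration formula and a recursion on five indices.
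* Guéré [G2] reproves that formula and deduces an integral refinement of his K3 theorem. He uses Iritani's theorem, its reconstruction by Birkhoff factorization, and a Mellin–Barnes computation of its initial condition.

In view of these works, I do not claim the statements of Theorem 1 or Corollary 6 as new.

### What is new

The contribution is the proof. Write $H(V)$ for the **even** rational cohomology of $V$. Suppose that $\dim V\le 2$, or that $V$ is a fourfold with $h^{2,0}=0$. Then $H(V)$ is the orthogonal sum of $T(V)$ and the Hodge classes. We let the orthogonal group $O(T(V))$ act on $H(V)$, fixing the Hodge classes. Its elements need not preserve the Hodge decomposition.

For such a fourfold $Y$, let
$$G(Y)\subset O(T(Y))$$
be the subgroup preserving all genus-zero descendant Gromov–Witten invariants with insertions from $H(Y)$.

**Theorem 2.** *Let $Y$ be a fourfold with $h^{2,0}(Y)=0$, and let $\widetilde Y$ be its blow-up along a smooth connected $Z$ of codimension at least two. Under the classical decomposition $T(\widetilde Y)=T(Y)\oplus T(Z)$,*
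$$G(\widetilde Y)=G(Y)\times O(T(Z)).$$

Working with a group keeps the argument short. The degeneration formula is a sum of contractions of tensors, and any contraction of invariant tensors is invariant. So we never have to evaluate the correction terms or follow transcendental classes through them. One induction, on degree and on a count of marked points, suffices. No quantum product, Novikov ring or eigenvalue appears, and no Gromov–Witten invariant of the cubic is computed.

Several ideas are borrowed.

* Following transcendental lattices through blow-ups is Kulikov's idea [Ku].
* Using Gromov–Witten theory to keep the contribution of a surface in one piece is due to [KKPY], and the degeneration formula was applied to this problem in [O].
* The triangular inversion in Proposition 5 is a genus-zero version of the method of Maulik–Pandharipande [MP] and Hu–Li–Ruan [HLR].
* Irreducibility under a group, in their case monodromy, replaces quantum computations in [BFGMP].

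## 2. Tools

Besides classical facts about surfaces, lattices and periods, we use three published results.

**Weak factorization** [AKMW, Theorem 0.1.1]. Two birational varieties are joined by a chain of blow-ups and blow-downs of smooth projective varieties along smooth connected centres.

For the other two we need notation. All invariants have connected domains of genus zero. An insertion $\gamma\psi^m\in H(V)[\psi]$ stands for $\mathrm{ev}^*\gamma$ times the $m$-th power of the cotangent line class. For a smooth divisor $E\subset V$, put
$$B=\bigoplus_{\mu\ge1}H(E)\,e_\mu ,$$
where $\eta e_\mu$ denotes a point of contact order $\mu$ carrying the class $\eta$. The relative invariants
$$\langle x_1,\dots,x_n\mid b_1,\dots,b_k\rangle^{V/E}_\beta$$
are multilinear in $x_i\in H(V)[\psi]$ and $b_i\in B$. They vanish unless the contact orders sum to $E\cdot\beta$.

**The degeneration formula** ([Li]; see also [AF, Theorem 0.4.1], [MP], [HLR]). Let $\iota:W\hookrightarrow M$ have codimension $r\ge1$ and normal bundle $N$. Let $p:\widetilde M\to M$ be the blow-up along $W$, with exceptional divisor $E$. If $r=1$, then $\widetilde M=M$ and $E=W$. Let $P=\mathbb P(N\oplus\mathcal O)\to W$ be the projective completion of $N$, with zero section $s$ and divisor at infinity $E$.

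Deformation to the normal cone degenerates $M$ to $\widetilde M\cup_EP$. For $x_i\in H(M)[\psi]$ and $y_i\in H(W)[\psi]$, it gives
$$
\langle x_1,\dots,x_n,\iota_*y_1,\dots,\iota_*y_k\rangle^M_\beta
=\sum_\Gamma\frac{\operatorname{Cont}(\Gamma)}{|\operatorname{Aut}\Gamma|}.
\tag{1}
$$
The sum runs over trees $\Gamma$ with the following decorations.

* Each vertex is labelled $\widetilde M$ or $P$, and adjacent vertices have different labels.
* Each vertex carries an effective or zero curve class. The images of these classes in $M$ sum to $\beta$.
* The $n+k$ markings are distributed among the vertices, with the last $k$ on $P$-vertices only.

At an $\widetilde M$-vertex, take the invariant of $(\widetilde M,E)$ with insertions $p^*x_i$. At a $P$-vertex, take the invariant of $(P,E)$ whose insertions are the pull-backs of the $x_i|_W$ and the classes $s_*y_i$. Then $\operatorname{Cont}(\Gamma)$ is obtained by contracting these invariants along each edge with
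$$\Delta=\sum_{\mu\geq 1}\mu\sum_a\eta_ae_\mu\otimes\eta^ae_\mu,$$
where $\eta_a,\eta^a$ are dual bases of $H(E)$. Only finitely many trees contribute.

Here $x_i$ has been extended over the degeneration by pull-back, and $\iota_*y_i$ by push-forward from the proper transform of $W\times\mathbb A^1$. The general formula also allows odd classes on edges, but these contribute nothing. Indeed, a nonempty set of edges in a tree has a vertex meeting exactly one of them, and an invariant with exactly one odd insertion vanishes.

**One invariant of projective space** [HLR, Theorem 7.1]. Let $\zeta$ be the hyperplane class of $\mathbb P^{r-1}$. For $\mu\ge1$ and $0\le t<r$,
$$
\big\langle[\mathrm{pt}]\,\psi^{r(\mu-1)+t}\ \big|\ \zeta^{r-1-t}e_\mu\big\rangle^{\mathbb P^r/\mathbb P^{r-1}}_{\mu}
=\frac1{\mu^{t+1}((\mu-1)!)^r}.
\tag{2}
$$
We use only that this number is nonzero.

## 3. Proof of Theorem 2

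Write $\varphi:\widetilde Y\to Y$ for the blow-up, $j:E\hookrightarrow\widetilde Y$ for the exceptional divisor, and $\pi:E\to Z$ for the projection. The classical blow-up formula gives an orthogonal decomposition of integral Hodge structures
$$
T(\widetilde Y)_{\mathbb Z}=\varphi^*T(Y)_{\mathbb Z}\perp j_*\pi^*T(Z)_{\mathbb Z}.
\tag{3}
$$
The map $\varphi^*$ preserves the intersection form, and $j_*\pi^*$ reverses its sign.

### 3.1. Every symmetry preserves the decomposition

For this step we may assume that $Z$ is a surface, since otherwise $T(Z)=0$. Let $f$ be the class of a fibre of $\pi$. The curves of class $f$ are exactly these fibres. They are unobstructed, with normal bundle $\mathcal O^2\oplus\mathcal O(-1)$. The two-pointed moduli space is $E\times_ZE$, so
$$\langle u,v\rangle_f^{\widetilde Y}=\int_Z\pi_*j^*u\cdot\pi_*j^*v .$$
The map $\pi_*j^*$ kills $\varphi^*T(Y)$ and sends $j_*\pi^*a$ to $-a$. Hence the radical of this form on $T(\widetilde Y)$ is $\varphi^*T(Y)$. Every element of $G(\widetilde Y)$ preserves this radical and its orthogonal complement. Thus
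$$G(\widetilde Y)\subset O(T(Y))\times O(T(Z)).$$

For the rest of the section, fix any
$$g=(g_Y,g_Z)\in O(T(Y))\times O(T(Z)).$$
We must show that $g\in G(\widetilde Y)$ if and only if $g_Y\in G(Y)$. The words *invariant* and *equivariant* will refer to $g$.

### 3.2. Two degenerations

We apply (1) in the two cases
$$(M,W)=(Y,Z)\qquad\text{and}\qquad(M,W)=(\widetilde Y,E).$$
In both, the pair $(\widetilde M,E)$ is $(\widetilde Y,E)$, and $P$ is a tower of projective bundles over $Z$. We treat the two cases together.

The element $g$ acts by isometries on $H(Y)$, $H(\widetilde Y)$ and $H(Z)$. On $H(Z)$ it is a ring automorphism, because $\dim Z\le2$.

The rings $H(E)$ and $H(P)$ are free $H(Z)$-modules, with bases of monomials in the relative hyperplane classes. Let $g$ act on the coefficients. This action fixes the Hodge classes and preserves integrals. It also preserves products, since the structure constants are algebraic classes. In particular, $\Delta$ is invariant.

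All the maps on cohomology that occur in (1) are equivariant:

* For $\varphi^*$ and the bundle pull-backs, this holds by definition.
* Restriction $H(Y)\to H(Z)$ sends Hodge classes to Hodge classes. It kills $T(Y)$, which has degree four and is orthogonal to every surface class.
* Restriction $H(\widetilde Y)\to H(E)$ sends Hodge classes to Hodge classes, kills $\varphi^*T(Y)$, and sends $j_*\pi^*a$ to $c_1(\mathcal O_E(E))\,\pi^*a$.
* The map $\iota_*$ is adjoint to one of these two restrictions.
* The map $s_*$ is pull-back followed by multiplication by the algebraic class $[s(W)]$.

**Lemma 3.** *The element $g$ preserves all relative invariants of $(P,E)$.*

*Proof.* If $T(Z)=0$, then $g$ acts trivially on $H(P)$ and $H(E)$. Otherwise $Z$ is a surface with $p_g>0$, so it is not uniruled. Fix a curve class on $P$, and let $\gamma$ be its image in $Z$.

Suppose $\gamma\ne0$. The image $D$ of the evaluation map $\overline M_{0,1}(Z,\gamma)\to Z$ is closed and covered by rational curves. It is therefore a finite union of curves. A class in $T(Z)$ has degree zero on each of them, so it vanishes in $H^2(D,\mathbb Q)$.

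Every evaluation map of our relative moduli space, followed by the projection to $Z$, lands in $D$. So the integral vanishes whenever an insertion lies in the ideal generated by $T(Z)$. Since $g$ is the identity modulo this ideal, it preserves the integral.

Suppose $\gamma=0$. Then all the evaluation maps have the same projection to $Z$. By multilinearity, take each insertion to be a class $\delta_i\in H(Z)$ times a monomial in $\psi$ and the relative hyperplane classes. By the projection formula, the integral equals
$$\int_Z\xi\cdot\prod_i\delta_i$$
for an algebraic class $\xi$ independent of the $\delta_i$. This is invariant, because $g$ preserves products and integrals and fixes $\xi$. ∎

Next consider a $P$-vertex with a single edge, whose class is a multiple of the class $F$ of a line in a fibre of $P\to W$. If it has one marking $y\in H(W)[\psi]$, or no marking, it supplies its neighbour with the respective insertion
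$$
c(y)=\sum_{\mu,a}\mu\,\langle s_*y\mid\eta^ae_\mu\rangle^{P/E}_{\mu F}\;\eta_ae_\mu,
\qquad
\varepsilon=\sum_{\mu,a}\mu\,\langle\ \mid\eta^ae_\mu\rangle^{P/E}_{\mu F}\;\eta_ae_\mu .
$$

**Lemma 4.** *The map $c:H(W)[\psi]\to B$ is an equivariant isomorphism. Moreover, $\varepsilon=0$ if $r\ge2$, and $\varepsilon\in\mathbb Qe_1$ if $r=1$.*

*Proof.* The moduli space of class $\mu F$, with one contact point and $n$ other markings, has virtual dimension
$$\dim E+r\mu+n-1.$$
For $n=0$, the push-forward of its virtual class to $E$ vanishes unless $r=\mu=1$. In that case it is a multiple of $[E]$. This proves the claim about $\varepsilon$.

For $n=1$, the same count shows that the $e_\mu$-component of $c(\psi^m)$ has complex codimension $m-r(\mu-1)$ in $E$. In particular, only finitely many $\mu$ occur. The map $c$ is $H(W)$-linear because the curves lie in fibres, and it is equivariant by Lemma 3.

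Let $\zeta$ be the relative hyperplane class of $E\to W$. The elements
$$v_{r(\mu-1)+t}=\zeta^te_\mu\qquad(\mu\ge1,\ 0\le t<r)$$
form an $H(W)$-basis $v_0,v_1,\dots$ of $B$. The codimension count gives
$$c(\psi^m)=\sum_{l\le m}a_{ml}\,v_l,\qquad a_{ml}\in H^{2(m-l)}(W,\mathbb Q).$$

The diagonal entry $a_{mm}$ is a number, so it can be computed over one point of $W$. The moduli space is locally the product of $W$ with the moduli space for $(\mathbb P^r,\mathbb P^{r-1})$, and in genus zero the base contributes no obstructions. Hence, for $m=r(\mu-1)+t$, the entry $a_{mm}$ is $\mu$ times (2). Thus $c$ is triangular with invertible diagonal entries. ∎

### 3.3. Transferring the symmetry

Regard $H(Y)$ as a subspace of $H(\widetilde Y)$ through $\varphi^*$. Consider the following condition, which does not depend on the choice of $(M,W)$.

> **(R)** The element $g$ preserves all the forms $\langle x_1,\dots,x_n\mid b_1,\dots,b_k\rangle^{\widetilde Y/E}_{\widetilde\beta}$ with $x_i\in H(Y)[\psi]$ and $b_i\in B$.

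**Proposition 5.** *For each of $M=Y$ and $M=\widetilde Y$, the element $g$ preserves the Gromov–Witten invariants of $M$ if and only if* (R) *holds.*

*Proof.* In both cases $H(M)=H(Y)+\iota_*H(W)$. So $g$ preserves the invariants of $M$ if and only if it preserves all the forms
$$I_\beta(x;y)=\langle x_1,\dots,x_n,\iota_*y_1,\dots,\iota_*y_k\rangle^M_\beta,
\qquad x_i\in H(Y)[\psi],\quad y_i\in H(W)[\psi].$$
If (R) holds, then by Lemma 3 every term of (1) is a contraction of invariant tensors. So $I_\beta$ is invariant.

Conversely, assume that every $I_\beta$ is invariant. Define the *brackets*
$$
[x_1,\dots,x_n\mid b_1,\dots,b_k]_\beta
=\sum_{p_*\widetilde\beta=\beta}\ \sum_{l\ge0}\frac1{l!}
\langle x_1,\dots,x_n\mid b_1,\dots,b_k,\underbrace{\varepsilon,\dots,\varepsilon}_{l}\rangle^{\widetilde Y/E}_{\widetilde\beta}.
$$
Once the contact orders of the $b_i$ are fixed, at most one term survives. If $r\ge2$, then $l=0$, and $\widetilde\beta$ is determined by $p_*\widetilde\beta$ and $E\cdot\widetilde\beta$. If $r=1$, then $\widetilde\beta=\beta$, and $E\cdot\beta$ determines $l$.

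In particular, each relative invariant in (R) whose contact orders sum to $E\cdot\widetilde\beta$ is itself a bracket. It therefore suffices to prove that all brackets are invariant.

Fix an ample divisor on $M$, and measure the degree of a curve class by its image in $M$. We use induction on $\deg\beta$ and, for fixed degree, on $2n+k$.

Expand $I_\beta(x;y)$ by (1). Suppose every $\widetilde Y$-vertex of a tree has degree less than $\deg\beta$. Then its contribution is invariant, by induction and Lemma 3.

In any other contributing tree, one $\widetilde Y$-vertex has degree $\deg\beta$, and all remaining vertices have degree zero. A $\widetilde Y$-vertex of degree zero can have no edge, since a curve contracted by $p$ has nonpositive intersection with $E$. So the tree is a star. Its centre is the only $\widetilde Y$-vertex, and its leaves are $P$-vertices whose classes are multiples of $F$.

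Fix the leaves that carry markings, together with their markings and classes. Sum over the class of the centre and over the unmarked leaves, which $\operatorname{Aut}\Gamma$ permutes. The result is a bracket of class $\beta$. Its arguments are the $n'$ insertions $x_i$ left at the centre, and $k'$ elements of $B$, one for each marked leaf. By Lemma 3, these elements depend equivariantly on the insertions at the leaves.

There are $(n-n')+k$ markings on the leaves, so $k'\le(n-n')+k$. Hence
$$2n'+k'\le n'+n+k\le 2n+k.$$
If $2n'+k'<2n+k$, the contribution is invariant by induction. Equality holds only when all the $x_i$ lie at the centre and each $y_i$ is alone on its leaf. Therefore
$$I_\beta(x;y)=[x_1,\dots,x_n\mid c(y_1),\dots,c(y_k)]_\beta+(\text{an invariant form}).$$
The left side is invariant, and $c$ is an equivariant isomorphism. So the bracket is invariant, which completes the induction. ∎

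Applying Proposition 5 twice gives
$$g_Y\in G(Y)\iff(\mathrm R)\iff g\in G(\widetilde Y).$$
Together with §3.1, this proves Theorem 2. ∎

## 4. Rational fourfolds

Call a minimal nonzero $G(Y)$-stable subspace of $T(Y)$ a *block*. Say that a subspace *comes from a surface* $S$ if it is a Hodge substructure whose integral lattice is Hodge isometric to $T(S)_{\mathbb Z}$, after a Tate twist and a change of sign of the form.

**Corollary 6.** *Every block of a rational fourfold comes from a surface. If $X$ is a rational cubic fourfold, then $T(X)$ comes from a surface.*

*Proof.* The orthogonal group of a nonzero nondegenerate rational quadratic space acts irreducibly. Indeed, let $U\ne0$ be stable, and let $v$ be a non-isotropic vector not orthogonal to $U$. Reflection in $v$ shows that $v\in U$. Such vectors are Zariski dense, so they span the space.

In the situation of Theorem 2, we have $(1,-1)\in G(\widetilde Y)$. Every stable subspace of $T(\widetilde Y)$ is therefore the sum of its intersections with $T(Y)$ and $T(Z)$. So the blocks of $\widetilde Y$ are exactly the blocks of $Y$, together with $T(Z)$ if it is nonzero.

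By (3), the property "every block comes from a surface" thus holds for $\widetilde Y$ if and only if it holds for $Y$. It holds vacuously for $\mathbb P^4$. Since all rational fourfolds have $h^{2,0}=0$, weak factorization proves the first assertion.

For a cubic fourfold, $h^{4,0}=0$ and $h^{3,1}=1$. In any splitting of the polarizable Hodge structure $T(X)\neq0$ into two summands, one summand therefore consists of Hodge classes, and so is zero. Hence $T(X)$ is irreducible. If $X$ is rational, any block is a nonzero Hodge substructure, so it equals $T(X)$. ∎

## 5. Proof of Theorem 1 and of Fay's theorem

For a nondegenerate integral lattice $L$, let $D(L)=L^\vee/L$, with its $\mathbb Q/\mathbb Z$-valued bilinear form. Write $-D(L)$ for the same group with the opposite form. We use two textbook facts.

* If $L$ and $L'$ are each other's orthogonal complements in a unimodular lattice, then $D(L)\cong-D(L')$ [N, §1].
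* A positive definite unimodular lattice of rank three is isometric to $\mathbb Z^3$ [MH, Chapter II].

**Proof of Theorem 1.** The lattice $A=A(X)$ has rank two and discriminant $d$. It is positive definite by the Hodge–Riemann relations. Since $b_4(X)=23$, Corollary 6 gives a surface $S$ with $p_g=1$ and $\dim T(S)=21$.

Passing to the minimal model does not change $T(S)_{\mathbb Z}$, so we may assume $K_S^2\ge0$. Noether's formula gives
$$b_2(S)=22-8q(S)-K_S^2\le22 .$$
Hence $\operatorname{NS}(S)/\text{torsion}=\mathbb Z\ell$, with $\ell^2>0$.

Both $H^4(X,\mathbb Z)$ and $H^2(S,\mathbb Z)/\text{torsion}$ are unimodular, so
$$D(A)\cong-D(T(X)_{\mathbb Z})\cong D(T(S)_{\mathbb Z})\cong-D(\mathbb Z\ell).$$
In particular, $\ell^2=d$.

Let $\Lambda\subset A^\vee\oplus(\mathbb Z\ell)^\vee$ be the preimage of the graph of this isomorphism. The graph is isotropic, so $\Lambda$ is an integral lattice. It contains $A\perp\mathbb Z\ell$ with index $d$, so it is unimodular. The graph meets $D(\mathbb Z\ell)$ trivially, so $\ell$ is primitive in $\Lambda$. Finally, $\Lambda$ is positive definite of rank three. Thus $\Lambda\cong\mathbb Z^3$.

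The vector $h^2\in A$ has square $3$. After changing signs of coordinates, it is $(1,1,1)$. The primitive vector $\ell$ is orthogonal to it, so $\ell=(x,y,-x-y)$ with $x,y$ coprime. Therefore
$$d=\ell^2=2(x^2+xy+y^2).\qquad∎$$

**Proof of Fay's theorem.** The class $(d/2,-3)$ vanishes exactly when $d/2$ is a norm from $\mathbb Q(\sqrt{-3})$. The Eisenstein integers form a principal ideal domain with norm form $x^2+xy+y^2$, and the inert primes are those congruent to $2$ modulo $3$. So $\beta_d=0$ is equivalent to $(**')$, and Theorem 1 gives part 1.

If $\beta_d\ne0$, Theorem 1 shows that
$$\{X\in\mathcal C_d: X\text{ is rational}\}\subset\{X\in\mathcal C_d:\operatorname{rk}A(X)\ge3\}.$$
This implies the containment in part 2, without the real multiplication alternative.

The period map of cubic fourfolds is an algebraic open immersion [Ha, §2.2]. In the period domain, two independent rational primitive classes are both of type $(2,2)$ only along a locus of codimension two. So the cubics with $\operatorname{rk}A(X)\ge3$ lie in countably many closed subvarieties of codimension two in the moduli space. A very general point of the divisor $\mathcal C_d$ avoids them, and is therefore irrational. ∎

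## References

[AF] D. Abramovich, B. Fantechi, *Orbifold techniques in degeneration formulas*, Ann. Sc. Norm. Super. Pisa 16 (2016); arXiv:1103.5132.

[AKMW] D. Abramovich, K. Karu, K. Matsuki, J. Włodarczyk, *Torification and factorization of birational maps*, J. Amer. Math. Soc. 15 (2002), 531–572.

[BFGMP] V. Benedetti, A. Fay, J. Guéré, L. Manivel, N. Perrin, *An atomic criterion for irrationality without quantum computations*, arXiv:2607.26718.

[F] A. Fay, *Hasse obstructions to rationality for special fourfolds*, arXiv:2609.06759.

[G1] J. Guéré, *On the irrationality of cubic fourfolds*, arXiv:2603.04518.

[G2] J. Guéré, *Integral Hodge structures and atoms of fourfolds*, arXiv:2610.40811.

[Ha] B. Hassett, *Special cubic fourfolds*, Compositio Math. 120 (2000), 1–23.

[HLR] J. Hu, T.-J. Li, Y. Ruan, *Birational cobordism invariance of uniruled symplectic manifolds*, Invent. Math. 172 (2008), 231–275; arXiv:math/0611592.

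[I] H. Iritani, *Quantum cohomology of blowups*, arXiv:2307.13555; *Notes on the decomposition theorem for blowups*, arXiv:2604.10028.

[KKPY] L. Katzarkov, M. Kontsevich, T. Pantev, T. Y. Yu, *Birational invariants from Hodge structures and quantum multiplication*, arXiv:2508.05105.

[Ku] Vik. S. Kulikov, *A remark on the nonrationality problem for generic cubic fourfolds*, Math. Notes 83 (2008).

[Li] J. Li, *A degeneration formula of GW-invariants*, J. Differential Geom. 60 (2002), 199–293.

[MH] J. Milnor, D. Husemoller, *Symmetric Bilinear Forms*, Springer, 1973.

[MP] D. Maulik, R. Pandharipande, *A topological view of Gromov–Witten theory*, Topology 45 (2006), 887–918.

[N] V. V. Nikulin, *Integral symmetric bilinear forms and some of their applications*, Math. USSR Izv. 14 (1980), 103–167.

[O] OpenAI, preprint on the irrationality of very general cubic fourfolds in Hassett divisors of large discriminant (2026), as described in [G2].
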